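\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\cE}{\mathcal E}
\newcommand{\cF}{\mathcal F}
\newcommand{\cJ}{\mathcal J}
\newcommand{\one}{\mathbf 1}
\newcommand{\Hp}{H_{\rm per}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\im}{Im}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\Ran}{Ran}
\DeclareMathOperator{\dist}{dist}

\begin{document}
\title{On the Lifetime of Crystal Electrons:\\ Zener's Law for Arbitrary Periodic Potentials}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Let $H=-\frac{d^2}{dx^2}+V-Fx$ with $V$ real, periodic and locally square integrable. We prove that a state in a Bloch band has lifetime $e^{(S+o(1))/F}$, where $S$ is twice the sum of the tunnelling actions of all gaps above the band. This holds as $F\to0$ outside an explicit set of density zero. For analytic $V$ we obtain the corresponding widths of the Wannier--Stark resonances, known so far only for finitely many open gaps. The proof rests on an exact sum rule valid at every field strength.
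\end{abstract}

\section{Introduction}

Let $V$ be a real $2\pi$-periodic function with $\|V\|^2:=\int_0^{2\pi}V^2<\infty$. After a shift of the energy, $V$ has mean zero. For $F>0$ the operators
\[
\Hp:=-\frac{d^2}{dx^2}+V,\qquad H:=\Hp-Fx
\]
are essentially selfadjoint on $C_0^\infty(\R)$, see \cite{ABDN,RS}. Let $B_1,B_2,\dots$ be the bands of $\Hp$, and let $e^{\pm2\pi\kappa(E)}$, $\kappa\ge0$, be the moduli of its Floquet multipliers. The \emph{Zener exponent} of $B_n$ is
\[
S_n:=2\int_{\max B_n}^\infty\kappa(E)\,dE .
\]
It is finite, and positive unless all gaps above $B_n$ are closed.

If $S_n>0$, then $B_n$ lies in a bounded connected component $\Sigma$ of the spectrum of $\Hp$. This component consists of $m\ge1$ bands with a common exponent $S$. We denote its spectral projection by $P$. The adiabatic approximation attaches to $B_n$ the ladder of levels $F\theta_n+2\pi F\Z$, where
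\[
\theta_n=\overline\cE/F+\gamma_n .
\]
Here $\overline\cE$ is the mean Bloch energy in $\Sigma$, and $\gamma_n$ is a Berry phase independent of $F$, defined in Section \ref{sec:ad}. Fix a set $\cF$ of fields which avoids the crossings of ladders: for each pair $n\ne l$ with $S_n,S_l>0$,
\begin{equation}\label{nonres}
\dist(\theta_n-\theta_l,2\pi\Z)\ge F^{1/3}\quad\text{for all small }F\in\cF .
\end{equation}
For one pair, the excluded fields in $(0,h)$ have measure $O(h^{4/3})$. By a diagonal argument $\cF$ can therefore be chosen with $|\cF\cap(0,h)|/h\to1$ as $h\to0$.

We show that the electron stays in its band up to the Zener time and is gone afterwards:

\begin{theorem}\label{life}
Let $\Sigma,P,S$ be as above, $\psi\in\Ran P$ and $\eps,R>0$. As $F\to0$ in $\cF$:
\begin{itemize}
\item[(i)] $\|(1-P)e^{-itH}\psi\|\to0$ uniformly for $|t|\le e^{(S-\eps)/F}$;
\item[(ii)] $\|Pe^{-itH}\psi\|+\|\one_{|x|\le R/F}\,e^{-itH}\psi\|\to0$ uniformly for $|t|\ge e^{(S+\eps)/F}$.
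\end{itemize}
\end{theorem}

For analytic $V$ the resolvent kernel of $H$ continues meromorphically through the real axis. Its poles are the Wannier--Stark resonances.

\begin{theorem}\label{res}
Let $V$ be real analytic, and let $\eps>0$ differ from all $S_n$.
\begin{itemize}
\item[(i)] For all small $F$, every resonance satisfies $|\im E|\ge e^{-(S_1+\eps)/F}$.
\item[(ii)] For small $F\in\cF$, the resonances with $|\im E|\le e^{-\eps/F}$ are simple and form exactly one ladder $E_n+2\pi F\Z$ for each $n$ with $S_n>\eps$. Moreover $\re E_n=F\theta_n+O(F^{4/3})$ and
\[
\lim_{F\to0,\,F\in\cF}F\log|\im E_n|=-S_n .
\]
\item[(iii)] If $\Sigma=B_n$ and $\psi\in\Ran P$ is normalized, then as $F\to0$ in $\cF$
\[
\sup_{l\in\mathbb N}\big|\langle\psi,e^{-ilH/F}\psi\rangle-e^{-ilE_n/F}\big|\to0 .
\]
\end{itemize}
\end{theorem}

Both theorems follow from Theorem \ref{sum}. For smooth $V$ and every $F$, it identifies the squared $H^{1/2}$ norm of the logarithm of the spectral density with $\|V\|^2/4F$. The restriction to $\cF$ cannot be dropped in Theorem \ref{res}(ii), see Remark \ref{cross}. We do not determine the prefactors, nor the individual widths at the excluded fields.

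Tunnelling through one gap was computed by Zener \cite{Ze}; see \cite{Ne} for a review of the subject. Asch, Bentosela, Duclos and Nenciu \cite{ABDN} pose the general problem of how the reflections at the band edges add up to localization or to resonances. They bound the effect of these reflections at high momentum. Avron \cite{Av} gave a formula for the widths when finitely many gaps are open. For infinitely many gaps he argued qualitatively that the width is exponentially small on average, with large oscillations caused by resonances between bands.

For finite gap potentials, rigorous asymptotics including the prefactors are due to Buslaev, Dmitrieva and Grigis \cite{BD,BuG}; see also \cite{GS}. The resonances were defined in \cite{HH}, and their existence for large fields or in a semiclassical regime was shown in \cite{AF,BG,CH}. For general analytic $V$ and small $F$, Sacchetti \cite{Sa} proved existence. Asch and Briet \cite{AB} proved a bound $|\im E|\ge e^{-C/F}$, and Theorem \ref{res} gives the best constant for periodic $V$. Fedotov and Klopp \cite{FK} treat resonances of the cosine potential far from the real axis. To our knowledge the exponent of the lifetime was not known for any potential with infinitely many open gaps, not even for $V=\cos x$.

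The use of a sum rule to control a spectral measure follows Killip and Simon \cite{KS}. An approximate relation between Stark--Wannier operators and orthogonal polynomials on the circle appears in the work of Buslaev, Perelman, and Frank and Larson, see \cite{FL}. Formula \eqref{rho} below is a periodic analogue of the identity behind the integro-differential Painlev\'e II equation \cite{ACQ,CCR}. Lemma \ref{peaks} is in the spirit of the improved Moser--Trudinger inequalities \cite{CL}.

In Section \ref{sec:spec} we state the sum rule. Theorem \ref{life} is deduced in Section \ref{sec:dyn} and Theorem \ref{res} in Section \ref{sec:res}. Section \ref{sec:proof}, which is independent of these two, contains the proof of the sum rule.

\section{Spectral properties}\label{sec:spec}

We fix an arbitrary $F_0$ and take $F\le F_0$. The letter $C$ denotes constants which may vary. Consider the equation
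\begin{equation}\label{ode}
-y''+(V-Fx-E)y=0 .
\end{equation}
Put $\lambda:=\sqrt{-E-Fx}$ with $\re\lambda\ge0$, taking the limit from $\im E>0$ on the cut, and
\[
u_0:=\lambda^{-1/2}e^{-2\lambda^3/3F},\qquad f_0:=\lambda^{-1/2}e^{2\lambda^3/3F}.
\]
The next two lemmas, proved in Section \ref{sec:proof}, provide the solutions used in \cite{BD,FK}, with the uniformity we need.

\begin{lemma}\label{left}
Equation \eqref{ode} has a unique solution $u(x,E)$ with $u/u_0\to1$ as $x\to-\infty$. It is entire in $E$ and real for real $E$. It depends continuously on $V\in L^2$, locally uniformly in $(x,E)$. There is an $R$ such that, uniformly in $F$ and in the region $\re\lambda^2\ge\max\{R,|\im E|\}$,
\[
u=u_0\exp O\Big(\frac1{F|\lambda|}\Big),\qquad |u'/u-\lambda|\le1 .
\]
\end{lemma}

\begin{lemma}\label{jost}
Let $V$ range over a ball in the space of complex periodic $C^2$ functions of mean zero, and let $\im E\ge0$. There are solutions $u,f$ of \eqref{ode}, continuous in $(V,E,F)$, holomorphic in $V$, and holomorphic in $E$ for $\im E>0$, such that the ratios
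\[
\frac u{u_0},\quad\frac{u'}{\lambda u_0},\quad\frac f{f_0},\quad-\frac{f'}{\lambda f_0}
\]
are bounded by $e^{C/F}$ where $|\lambda|\ge1$. For fixed $F$, the first two tend to $1$ as $x\to-\infty$ and the last two as $x\to+\infty$, uniformly in $V$ and locally uniformly in $E$. All four tend to $1$ uniformly as $\im E\to\infty$.
\end{lemma}

In the setting of Lemma \ref{jost} define the Jost function $J:=\frac12(u'f-uf')$. Then $|J|\le e^{C/F}$, and $J\to1$ as $\im E\to\infty$. The normalizations commute with translations, so for $V_s:=V(\cdot+s)$
\begin{equation}\label{cov}
u_{V_s}(x,E+Fs)=u_V(x+s,E),\qquad J_{V_s}(E+Fs)=J_V(E),
\end{equation}
and likewise for $f$. In particular $J$ has period $2\pi F$.

For a real function $c(\theta)=\sum_{j\ne0}c_je^{ij\theta}$ put
\[
Q(c):=\sum_{j>0}j|c_j|^2,\qquad c(\zeta):=2\re\sum_{j>0}c_je^{ij\zeta}\quad(\im\zeta>0).
\]
For compactly supported $\psi\in L^2(\R)$ put $\widehat\psi(E):=\int u(x,E)\psi(x)\,dx$. The sum rule is:

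\begin{theorem}\label{sum}
For every $V$ as in the introduction and every $F>0$ there is a real $2\pi$-periodic function $c$ of mean zero such that, with $w:=e^c$,
\begin{equation}\label{spec}
\langle\phi,g(H)\psi\rangle=\frac1{4\pi}\int_\R g(E)\,\overline{\widehat\phi(E)}\,\widehat\psi(E)\,w(E/F)\,dE
\end{equation}
for all compactly supported $\phi,\psi$ and bounded Borel functions $g$, and
\begin{equation}\label{rule}
Q(c)\le\frac{\|V\|^2}{4F}.
\end{equation}
If $V$ is smooth, then $c(\zeta)=-2\log|J(F\zeta)|$ for $\im\zeta\ge0$, and equality holds in \eqref{rule}.
\end{theorem}

In particular the spectrum of $H$ is purely absolutely continuous in the whole class of potentials considered in \cite{ABDN}.

We collect some facts about $Q$. The Lebedev--Milin inequality \cite[\S5.1]{Du} states that
\begin{equation}\label{LM}
\frac1{2\pi}\int_0^{2\pi}e^{c}\,d\theta\le e^{Q(c)} .
\end{equation}
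Let $Q(\cdot,\cdot)$ be the real bilinear form of $Q$. For $\im\zeta>0$ let $K_\zeta(\theta):=-2\log|1-e^{i(\theta-\bar\zeta)}|$. Comparing Fourier coefficients gives
\begin{equation}\label{kernel}
c(\zeta)=2Q(c,K_\zeta),\qquad Q(K_\zeta,K_{\zeta'})=-\log|1-e^{i(\zeta'-\bar\zeta)}| .
\end{equation}
Hence, for $0<\im\zeta\le1$,
\begin{equation}\label{point}
|c(\zeta)|^2\le4Q(c)\Big(\log\frac1{\im\zeta}+C\Big).
\end{equation}

\section{Dynamics}\label{sec:dyn}

The idea is the following. Each band carries metastable states, and these force $w$ to have a peak of mass at least $e^{S_n/F}$. Such a peak contributes at least $S_n/F$ to $Q(c)$. These contributions add up to the right side of \eqref{rule}. So every peak must be nearly extremal, and this fixes its width. No analysis at the turning points is needed.

From now on $o(1)$ refers to $F\to0$, and powers of $F$ are absorbed into $e^{o(1/F)}$. For a $2\pi$-periodic set $A$ we write $\mu(A):=\int_{A\cap[0,2\pi)}w\,d\theta$.

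\subsection{The size of the left solution}

We need two classical trace formulas \cite{MO,KP}, and recall their proof.

\begin{lemma}\label{trace}
With $\kappa_0(E):=\sqrt{\max\{-E,0\}}$,
\[
\sum_{n\ge1}S_n=\frac{\|V\|^2}4,\qquad\int_\R(\kappa-\kappa_0)\,dE=0 .
\]
\end{lemma}

\begin{proof}
The quasimomentum $k(E)$ maps the upper half plane into the first quadrant. On the real axis $\im k=\kappa$, with $\re k=0$ below the spectrum and $\re k=n/2$ in the $n$-th gap $G_n$.

Let $\lambda=\sqrt{-E}$ be large, with $\re E\le0$. Then $-ik=\lambda+\langle\nu\rangle$, where $\nu$ is the small periodic solution of $\nu'+2\lambda\nu=V-\nu^2$ and $\langle\cdot\rangle$ is the mean. We have $2\lambda\langle\nu\rangle=-\langle\nu^2\rangle$, and $2\lambda\nu\to V$ in $L^2$. Therefore
\[
k^2=E-\frac{\|V\|^2+o(1)}{8\pi E}\qquad(|E|\to\infty).
\]
The Herglotz representation of $k^2$ now gives $\sum_n n\int_{G_n}\kappa=\|V\|^2/8$, which is the first formula. It follows that $\kappa-\kappa_0\in L^1$ and
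\[
k-\sqrt E=\frac1\pi\int\frac{(\kappa-\kappa_0)(t)}{t-E}\,dt .
\]
The left side is $O(|E|^{-3/2})$ on the imaginary axis, which gives the second formula.
\end{proof}

\begin{lemma}\label{size}
Fix $R$. Uniformly for $|E|\le R$, $|\im E|\le F$ and $|Fx|\le R$,
\[
F\log|u(x,E)|\le-\int_{\re E+Fx}^\infty\kappa+o(1).
\]
If $E$ is real and $E+Fx<\min B_1$, then $u>0$ and equality holds.
\end{lemma}

\begin{proof}
Let $L$ be large. At any point $x_0$ with $\re E+Fx_0=-L+O(F)$, Lemma \ref{left} gives
\[
F\log|u(x_0)|=-\tfrac23L^{3/2}+O(L^{-1/2})+o(1),\qquad|u'(x_0)|\le C_L|u(x_0)| .
\]
Take $x_0\in2\pi\Z$ and divide $[x_0,x]$ into blocks of $M$ periods and a remainder. The transfer matrix of a block starting at $y$ is $T(e)^M+O_{L,M}(F)$, where $T(e)$ is the monodromy matrix of $\Hp$ at $e=\re E+Fy$. By Riemann sums, $F\log|u(x)|$ exceeds $F\log|u(x_0)|$ by at most
\[
\int_{-L}^{\re E+Fx}\frac{\log\|T(e)^M\|}{2\pi M}\,de+o(1).
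\]
As $M\to\infty$ the integrand converges boundedly to $\kappa(e)$. By Lemma \ref{trace}, $\int_{-L}^\infty\kappa-\frac23L^{3/2}\to0$ as $L\to\infty$. This proves the inequality.

Now let $e=E+Fy<\min B_1$, and let $v>0$ be the Floquet solution of $\Hp$ at energy $e$ which decays at $-\infty$. The Wronskian $u'v-uv'$ vanishes at $-\infty$. On $(-\infty,y]$ it increases as long as $u>0$. So $u/v$ is positive and increasing there, and $u(y)\ge e^{2\pi\kappa(e)}u(y-2\pi)$. Multiplying these inequalities between $x_0\in x-2\pi\mathbb N$ and $x$ gives the lower bound.
\end{proof}

\subsection{Adiabatic motion}\label{sec:ad}

Let $\Sigma$ consist of $m$ bands. In the Bloch representation $\Hp$ has fibres $h(k)=(-i\partial_x+k)^2+V$ on $L^2(\R/2\pi\Z)$. States satisfy $\psi(k+1)=e^{-ix}\psi(k)$, and the position operator is $i\partial_k$. As in \cite{ABDN},
\[
(e^{-itH}\psi)(k+Ft)=\mathcal U(k+Ft,k)\psi(k),\qquad iF\partial_k\,\mathcal U(k,k')=h(k)\,\mathcal U(k,k').
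\]
The eigenvalues of $h(k)$ solve $\Delta(\cE)=\cos2\pi k$, where $\Delta$ is the Hill discriminant. They are simple except at closed gaps. There $k\in\frac12\Z$ and $\Delta''\ne0$, so two analytic branches cross transversally.

Following one branch through these crossings, we obtain an analytic eigenvalue $\cE(k)$ of period $m$, which sweeps $\Sigma$ once upwards and once downwards. Let $\varphi(k)$ be an analytic normalized eigenvector with $\langle\varphi,\varphi'\rangle=0$, and put $\varphi_l(k):=e^{ilx}\varphi(k+l)$. Then $\varphi_0(k),\dots,\varphi_{m-1}(k)$ form an orthonormal basis of the fibre of $\Ran P$, and $\varphi_m=e^{-i\gamma}\varphi_0$ with a constant $\gamma$. We define
\[
\overline\cE:=\frac1m\int_0^m\cE(k)\,dk,\qquad\gamma_n:=\frac{\gamma+2\pi n}m\quad(B_n\subset\Sigma).
\]
Put $U:=e^{-iH/F}$, $\delta:=F^{1/3}/10$, $I_n:=\theta_n+[-\delta,\delta]+2\pi\Z$ and $\Pi_n:=\one_{I_n}(H/F)$.

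\begin{lemma}\label{adia}
For $|t|\le m/F$ we have $\|(1-P)e^{-itH}P\|=O(F^{1/2})$. For $\psi\in\Ran P$,
\begin{equation}\label{split}
\psi=\sum_{B_n\subset\Sigma}\Pi_n\psi+o(1),\qquad\Pi_n\psi=\frac1m\sum_{l=0}^{m-1}e^{il\theta_n}U^l\psi+o(1).
\end{equation}
There is a unit vector $\psi\in\Ran P$ with $\|\Pi_n\psi\|^2\to1/m$ for all $B_n\subset\Sigma$.
\end{lemma}

\begin{proof}
We use the estimate of Born and Fock \cite{BF}: for bounded $k,k'$,
\begin{equation}\label{BF}
\mathcal U(k,k')\varphi(k')=e^{-\frac iF\int_{k'}^k\cE}\varphi(k)+O(F^{1/2}).
\end{equation}
Indeed, let $Y(s)=e^{\frac iF\int_s^k\cE}\,\mathcal U(k,s)$. Then $Y'=\frac iFY(h-\cE)$, so $\varphi(k)-Y(k')\varphi(k')=\int_{k'}^kY\varphi'\,ds$. Let $d=\dist(s,\frac12\Z)$. The region $d\le F^{1/2}$ contributes $O(F^{1/2})$. Elsewhere $\varphi'=(h-\cE)\omega$ with $\|\omega\|\le C/d$ and $\|\omega'\|\le C/d^2$. Since $Y\varphi'=-iFY'\omega$, an integration by parts gives \eqref{BF}.

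The first assertion follows. Also, up to $O(F^{1/2})$, the operator $U$ maps $\varphi_l(k)$ to $\exp(-\frac iF\int_{k+l}^{k+l+1}\cE)\,\varphi_{l+1}(k)$ in each fibre. Hence $\|(U^m-e^{-im\theta_n})P\|=O(F^{1/2})$. As $F^{1/2}/\delta\to0$, the spectral theorem gives the first formula in \eqref{split}. The second follows because $\frac1m\sum_le^{il(\theta_n-\theta)}$ is bounded by $1$, equals $1+o(1)$ on $I_n$, and is $o(1)$ on the other $m-1$ sets.

Finally, the state $\psi(k)=\varphi_0(k)$, $0\le k<1$, satisfies $\langle\psi,U^l\psi\rangle\to0$ for $0<l<m$. By \eqref{split} it has the last property.
\end{proof}

\begin{lemma}\label{small}
Let $\psi\in\Ran P$. There are compactly supported $\psi_F$, and $g_F\in C_0^\infty$ supported in a fixed bounded set, such that $g_F(H)\psi_F\to\psi$ and $b:=g_F\widehat\psi_F$ satisfies
\begin{equation}\label{b}
|b|+|b'|\le e^{-(S-o(1))/2F}.
\end{equation}
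Consequently, uniformly over $2\pi$-periodic Borel sets $A$,
\begin{equation}\label{dom}
\|\one_A(H/F)\psi\|\le e^{-(S-o(1))/2F}\mu(A)^{1/2}+o(1).
\end{equation}
\end{lemma}

\begin{proof}
As $F\to0$, $H\to\Hp$ on a common core, hence in the strong resolvent sense. So $g(H)\psi\to\psi$ whenever $g\in C_0^\infty$ equals $1$ on $\Sigma$. Let the support of $g=g_F$ shrink to $\Sigma$ so slowly that this remains true and $|g_F|+|g_F'|\le1/F$. Put $\psi_F=\one_{|x|\le F^{-1/2}}\psi$. We have $\int_e^\infty\kappa=S/2$ for $e\in\Sigma$. Thus \eqref{b} follows from Lemma \ref{size} and Cauchy's estimate. Then \eqref{spec} gives \eqref{dom}.
\end{proof}

\subsection{The peaks of the spectral density}

In the rest of this section $F\in\cF$.

\begin{lemma}\label{peaks}
There are $N=N(F)\le|\log F|$ and points $\zeta_n=\alpha_n+iy_n$, $n\le N$, with the following properties. Each fixed $n$ with $S_n>0$ is eventually at most $N$. The inequality \eqref{nonres} holds for all distinct $n,l\le N$, and $|\zeta_n-\theta_n|\le2\delta$. Finally,
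\[
\max_{n\le N}|F\log y_n+S_n|\to0,\qquad c=\sum_{n\le N}K_{\zeta_n}+r\quad\text{with}\quad FQ(r)\to0 .
\]
\end{lemma}

\begin{proof}
Fix $n$ with $S_n>0$. By Lemma \ref{adia} and \eqref{dom}, $\mu(I_n)\ge e^{(S_n-o(1))/F}$.

We convert this into a pointwise bound. Write $\zeta=\theta+iy$. Let $\chi$ be a standard cutoff, equal to $1$ for $|\zeta-\theta_n|\le\delta$ and supported in $|\zeta-\theta_n|\le3\delta/2$. If $c$ is smooth, then
\[
\int_\R\chi e^c\,d\theta=\iint_{y>0}y\,\Delta(\chi e^c)\le\iint_{\operatorname{supp}\chi,\ y>0}ye^c\big(|\Delta\chi|+|\nabla\chi|^2+2|\nabla c|^2\big).
\]
The integral of $|\Delta\chi|+|\nabla\chi|^2$ is independent of $\delta$. The integral of $|\nabla c|^2$ over a period is $4\pi Q(c)$. For general $c$, apply this to $c(\cdot+i\eta)$ and use Fatou's lemma as $\eta\downarrow0$. We obtain
\[
\mu(I_n)\le C(1+Q(c))\sup_{|\zeta-\theta_n|\le2\delta,\ y>0}ye^{c(\zeta)} .
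\]
By \eqref{rule} there is therefore a point $\zeta_n$ in this half disc with
\[
\Lambda_n:=F\big(c(\zeta_n)+\log y_n\big)\ge S_n-o(1).
\]

If only finitely many $S_n$ are positive, let $N$ be their number. Otherwise let $N\to\infty$ so slowly that $N\le|\log F|$, that \eqref{nonres} holds for $n,l\le N$, and that $\sum_{n\le N}(S_n-\Lambda_n)_+\to0$. Put $r=c-\sum K_{\zeta_n}$. The $\alpha_n$ are at least $6\delta$ apart modulo $2\pi$. So \eqref{kernel} gives
\[
Q(r)=Q(c)-\sum_{n\le N}\big(c(\zeta_n)+\log y_n\big)+O(N^2|\log F|).
\]
By \eqref{rule} and Lemma \ref{trace}, $FQ(c)\le\sum_{n\ge1}S_n$. Hence
\[
FQ(r)+\sum_{n\le N}(\Lambda_n-S_n)\le\sum_{n>N}S_n+o(1)=o(1).
\]
It follows that $FQ(r)\to0$ and $\max_n|\Lambda_n-S_n|\to0$.

Now let $\ell_n=-F\log y_n$. Evaluating $c=\sum K_{\zeta_l}+r$ at $\zeta_n$ gives $\Lambda_n=\ell_n+Fr(\zeta_n)+o(1)$. By \eqref{point}, $F|r(\zeta_n)|\le o(1)\sqrt{\ell_n+1}$. Thus $\ell_n=S_n+o(1)$, uniformly in $n$.
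\end{proof}

For $|\theta-\theta_n|\le5\delta$ the lemma gives $w\le|\theta-\zeta_n|^{-2}e^{r+o(1/F)}$. By \eqref{LM}, $\int_0^{2\pi}e^{qr}\le e^{o(1/F)}$ for every fixed $q$. H\"older's inequality with $q$ arbitrarily large then yields, for fixed $n$ and fixed $s>0$,
\begin{align}
\int_{|\theta-\theta_n|\le5\delta}w^j\,d\theta&\le e^{((2j-1)S_n+o(1))/F}\qquad(j=1,2),\label{mom}\\
\int_{e^{-s/F}\le|\theta-\alpha_n|\le3\delta}w\,d\theta&\le e^{(s+o(1))/F}.\label{tail}
\end{align}

\subsection{Proof of Theorem \ref{life}}

{\it ad (i):} We may assume $\eps<S$. Put $s=S-\eps/2$. By \eqref{dom} and \eqref{tail}, up to $o(1)$ the vector $\Pi_n\psi$ has its $H/F$-spectral support within $e^{-s/F}$ of $\alpha_n+2\pi\Z$. Write $t=l/F+t'$ with $l\in\Z$ and $0\le t'<1/F$. Then $|l|e^{-s/F}\to0$, so by \eqref{split}
\[
e^{-itH}\psi=\frac1m\sum_{B_n\subset\Sigma}\ \sum_{j=0}^{m-1}e^{-il\alpha_n+ij\theta_n}\,e^{-i(t'+j/F)H}\psi+o(1).
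\]
By Lemma \ref{adia}, each term is within $o(1)$ of $\Ran P$.

\medskip\noindent{\it ad (ii):} Let $\chi$ be a smooth periodic cutoff which equals $1$ on the $I_n$ with $B_n\subset\Sigma$, is supported within $2\delta$ of the corresponding $\theta_n+2\pi\Z$, and satisfies $|\chi'|\le C/\delta$. Then $\widetilde\psi:=\chi(H/F)g_F(H)\psi_F=\psi+o(1)$. Replace $b$ by $\chi(E/F)b$; the bound \eqref{b} remains valid.

Let $\phi$ be any unit vector supported in $|x|\le R/F$, and put $a=\overline{\widehat\phi}$. Write $w$ and $c$ for their values at $E/F$. Then $\int|a|^2w\,dE=4\pi$. By Lemma \ref{size}, $|a|+|a'|\le e^{o(1/F)}$ on bounded real sets, uniformly in $\phi$.

Let $\tau=\pi/|t|$, and let the subscript $\tau$ denote translation by $\tau$ in $E$. The translation changes the sign of $e^{-itE}$, so \eqref{spec} gives
\[
8\pi|\langle\phi,e^{-itH}\widetilde\psi\rangle|\le\int_T|(abw)_\tau-abw|\,dE,
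\]
where $T$ is the union of the supports of $b$ and $b_\tau$. We use the identity
\[
(abw)_\tau-abw=\big((ab)_\tau-ab\big)\sqrt{ww_\tau}+\big((ab\sqrt w)_\tau+ab\sqrt w\big)\big(\sqrt{w_\tau}-\sqrt w\big).
\]
By \eqref{b} and \eqref{mom}, the first term contributes at most $\tau e^{(S/2+o(1))/F}$. By the Cauchy--Schwarz inequality, the square of the contribution of the second term is at most
\[
C\sup|b|^2\int_T(w+w_\tau)|c_\tau-c|^2\le C\sup|b|^2\,\|w+w_\tau\|_{L^2(T)}\|c_\tau-c\|_{L^4(T)}^2 .
\]
The embedding $H^{1/4}\subset L^4$ gives $\|c_\tau-c\|^2_{L^4(T)}\le C(\tau/F)^{1/2}Q(c)$. With \eqref{b} and \eqref{mom}, the last display is at most $\tau^{1/2}e^{(S/2+o(1))/F}$. Since $\tau\le\pi e^{-(S+\eps)/F}$, both contributions tend to $0$. The supremum over $\phi$ gives $\|\one_{|x|\le R/F}e^{-itH}\psi\|\to0$.

It remains to treat $P$. The commutator $[x,P]$ is bounded, because the fibres of $P$ are smooth in $k$. On the core $C_0^\infty$ we have $FxP=F[x,P]+P(\Hp-H)$. Hence, for $\psi_0\in C_0^\infty$, $\|FxPe^{-itH}\psi_0\|\le C(\psi_0)$ for all $t$ and $F$. Let $\chi_R$ be a smooth cutoff to $|Fx|\le2R$, equal to $1$ for $|Fx|\le R$. Then $\|[\chi_R,P]\|=O(F)$, and
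\[
\|Pe^{-itH}\psi\|\le\|\chi_Re^{-itH}\psi\|+O(F)+C(\psi_0)/R+\|\psi-\psi_0\| .
\]
Let $F\to0$, then $R\to\infty$, then $\psi_0\to\psi$. \hfill$\Box$

\section{Resonances}\label{sec:res}

Let $V$ be analytic near the strip $|\im x|\le a$. By Lemma \ref{jost} and analyticity, \eqref{cov} extends to $0\le\im s\le a$. Thus
\[
J_V(E)=J_{V_{ia}}(E+iFa),\qquad f_V(x,E)=f_{V_{ia}}(x-ia,E+iFa)
\]
continue $J$ and $f$ to $\im E>-aF$, with $|J|\le e^{C/F}$. The resolvent kernel is $u(\min\{x,y\})f(\max\{x,y\})/2J$. So the resonances near the axis are the points $F\zeta$, where $\zeta$ is a zero of $\cJ(\zeta):=J(F\zeta)$. By Theorem \ref{sum}, these zeros lie in $\im\zeta<0$. We count them by the growth of $c=-2\log|\cJ|$ towards the axis.

\begin{lemma}\label{profile}
Let $F\to0$ along any sequence, and let $\alpha=\alpha(F)$ be real. Along a subsequence,
\[
p(s):=\lim\tfrac F2\,c(\alpha+ie^{-s/F})
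\]
exists for all $s>0$. It is continuous and piecewise linear on $(0,\infty)$, with $p(0+)=0$. If $s$ is not a break point, then $\cJ$ eventually has exactly $p'(s)$ zeros in $|\zeta-\alpha|\le e^{-s/F}$, counted with multiplicity. Furthermore
\begin{equation}\label{pbound}
2p(s)\le s+S_1 .
\end{equation}
\end{lemma}

\begin{proof}
Fix $\eta\in(0,1)$ and put $z_0=\alpha+ie^{-\eta/F}$. By \eqref{point} and \eqref{rule}, $|\cJ/\cJ(z_0)|\le e^{C/F}$ for $|\zeta-z_0|\le a/2$. Jensen's formula shows that there are $O(1/F)$ zeros in $|\zeta-z_0|\le a/4$. It also shows that at most $C/\eta$ of them, say $z_1,\dots,z_q$, lie in $|\zeta-\alpha|\le e^{-\eta/F}$.

By Landau's lemma \cite[\S3.9]{Ti}, for $|\zeta-z_0|\le a/8$ the function $\cJ'/\cJ$ differs by $O(1/F)$ from the sum of $1/(\zeta-z)$ over the zeros $z$ with $|z-z_0|\le a/4$. So $\cJ/\prod_i(\zeta-z_i)$ has logarithmic derivative $O(F^{-1}e^{\eta/F})$ for $|\zeta-\alpha|\le\frac12e^{-\eta/F}$. Hence, for some constant $D=D(F)\neq0$,
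\begin{equation}\label{fact}
\cJ(\zeta)=D(1+o(1))\prod_{i\le q}(\zeta-z_i)\qquad\text{for }|\zeta-\alpha|\le e^{-2\eta/F}.
\end{equation}
Write $|z_i-\alpha|=e^{-s_i/F}$. Since $\im z_i<0$, we obtain for $s\ge2\eta$
\[
\tfrac F2c(\alpha+ie^{-s/F})=-F\log|D|+\sum_i\min\{s,s_i\}+o(1).
\]
By \eqref{point} the left side is $O(\sqrt s)+o(1)$. Pass to a subsequence on which $q$ is constant and on which $F\log|D|$ and the $s_i\in[\eta,\infty]$ converge. Then let $\eta\to0$ diagonally. This proves everything except \eqref{pbound}.

Take $\phi=\one_{[-1,0]}$, and let $E$ range over the period $\min B_1-F[1,1+2\pi]$. Lemma \ref{size} gives $\widehat\phi(E)\ge e^{-(S_1+o(1))/2F}$. So \eqref{spec} gives $\mu(\R)\le e^{(S_1+o(1))/F}$. By Jensen's inequality for the Poisson integral, $e^{c(\zeta)}\le C\mu(\R)/\im\zeta$ for $\im\zeta\le1$. This is \eqref{pbound}.
\end{proof}

{\bf Proof of Theorem \ref{res}.} It suffices to argue along subsequences.

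{\it ad (i):} Suppose that a zero $z$ satisfies $|\im z|\le e^{-s/F}$ along a sequence of fields. Take $\alpha=\re z$. Then $p'\ge1$ on $(0,s)$, so $p(s)\ge s$. By \eqref{pbound}, $s\le S_1$.

{\it ad (ii):} Let $F\in\cF$. For any choice of $\alpha$, Lemma \ref{peaks} and \eqref{point} for $r$ give
\begin{equation}\label{pform}
p(s)=\min\{s,s_\alpha\},\qquad s_\alpha:=-\lim F\log\min_{n\le N}\dist(\alpha,\zeta_n+2\pi\Z).
\end{equation}
For $\alpha=\alpha_n$ we have $s_\alpha=S_n$. So exactly one zero $z_n^*$ is exponentially close to $\alpha_n$. It is simple, and $|z_n^*-\alpha_n|=e^{-(S_n+o(1))/F}$.

Conversely, let $z$ be a zero with $-F\log|\im z|\to s^*>0$. By (i), $s^*$ is finite. For $\alpha=\re z$ the function $p$ has a break at $s^*$, so $s_\alpha=s^*$. Thus, modulo $2\pi$, we have $|\alpha-\zeta_n|=e^{-(s^*+o(1))/F}$ for some $n$. Since $y_n\le|\alpha-\zeta_n|$, this index is bounded and $S_n\ge s^*$. Moreover $z$ is exponentially close to $\alpha_n$, so $z=z_n^*$ and $s^*\ge S_n$. Hence $s^*=S_n$. This argument applies in particular to $z_n^*$ itself, and (ii) follows with $E_n=Fz_n^*$.

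{\it ad (iii):} Consider the $H/F$-spectral measure of $g_F(H)\psi_F$, taken modulo $2\pi$. It equals $\beta w\,d\theta$, where
\[
\beta(\theta)=\frac F{4\pi}\sum_{j\in\Z}|b(F\theta+2\pi Fj)|^2,\qquad|\beta'|\le e^{-(S-o(1))/F}.
\]
By \eqref{split}, \eqref{dom} and \eqref{tail}, its mass is $1+o(1)$ on the interval $|\theta-\alpha_n|\le e^{-S/2F}$ and $o(1)$ elsewhere. By \eqref{mom}, replacing $\beta$ by $\beta(\alpha_n)$ on this interval costs $o(1)$ in total variation. By \eqref{fact}, $w$ is there a constant times $(1+o(1))|\theta-z_n^*|^{-2}$. So the measure is within $o(1)$, in total variation, of the Cauchy distribution with pole $z_n^*$, taken modulo $2\pi$. The Fourier coefficients of the latter are $e^{-ilz_n^*}$ for $l\ge0$. \hfill$\Box$

\begin{remark}\label{cross}\rm
If the first two gaps are open, the conclusion of Theorem \ref{res}(ii) cannot hold for all small $F$. Suppose that it did. The first two ladders would be singled out by their widths, and so would depend continuously on $F$. Since $\theta_1-\theta_2$ is unbounded, their real parts would coincide along a sequence $F\to0$. Taking $\alpha$ at this common point gives $p(S_1)\ge S_1+S_2$, which contradicts \eqref{pbound}. Thus two ladders cannot cross and keep their Zener widths, as predicted in \cite{Av}.
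\end{remark}

\section{Proof of the sum rule}\label{sec:proof}

Let $W$ be the periodic primitive of $V$ with mean zero. Note that $\lambda'=-F/2\lambda$.

\subsection{Construction of the solutions}

{\bf Proof of Lemma \ref{left}.} The ansatz $u'/u=\lambda+\nu$ leads to
\[
\nu(x)=\int_{-\infty}^xe^{-2\int_y^x\lambda}\,(V-\lambda'-\nu^2)(y)\,dy .
\]
In the stated region the kernel is bounded by $e^{-|\lambda(x)|(x-y)}$, so the term with $V$ is $O(|\lambda|^{-1/2})$. For large $R$ the right side is therefore a contraction on the ball $\sup|\nu|\le1$. Minkowski's inequality then gives $\|\nu\|_{L^2(x-1,x)}\le C/|\lambda(x)|$. The differential equation for $\nu$ can be written as
\[
\nu+\frac{\lambda'}{2\lambda}=\frac{(W-\nu)'}{2\lambda}-\frac{\nu^2}{2\lambda}.
\]
Integrate over $(-\infty,x)$. By parts, the first term on the right gives $O(1/|\lambda|)$. The second gives at most $C\int_{-\infty}^x|\lambda|^{-3}=O(1/F|\lambda|)$. So
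\[
u:=u_0\exp\int_{-\infty}^x\Big(\nu+\frac{\lambda'}{2\lambda}\Big)
\]
is a solution with the stated bounds. The fixed point is analytic in $E$ and continuous in $V$, and the integral converges locally uniformly. These properties extend to all $x$ by \eqref{ode}. All independent solutions grow at $-\infty$, which gives uniqueness. \hfill$\Box$

\medskip
{\bf Proof of Lemma \ref{jost}.} For $|\lambda|\ge R$ with $R$ large, put
\[
b_+=u_0\exp\Big(\frac W{2\lambda}-\frac V{4\lambda^2}\Big),\qquad b_-=f_0\exp\Big(-\frac W{2\lambda}-\frac V{4\lambda^2}\Big).
\]
Differentiation gives
\[
\frac{b_\pm'}{b_\pm}=\pm\lambda\pm\frac V{2\lambda}-\frac{\lambda'}{2\lambda}-\frac{V'}{4\lambda^2}+O(\lambda^{-3}),\qquad\frac{b_\pm''}{b_\pm}=\lambda^2+V+O(\lambda^{-2}).
\]
Hence $b_+'b_--b_+b_-'=2+O(\lambda^{-2})$. Write a solution of \eqref{ode} as
\[
(y,y')=v_1(b_+,b_+')+v_2\frac{b_+}{b_-}(b_-,b_-').
\]
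Variation of constants gives, for $v=(v_1,v_2)$,
\[
v_1'=O(\lambda^{-3})v,\qquad v_2'=\big(\log(b_-/b_+)\big)'v_2+O(\lambda^{-3})v .
\]
Since $\re\lambda\ge0$, the modulus of $b_-/b_+$ is nonincreasing up to a bounded factor. So the forward Volterra equations for $v$ have kernel $O(|\lambda|^{-3})$, and
\[
\int_{|\lambda|\ge R}|\lambda|^{-3}dx\le\frac CF\min\{1,(\im E)^{-1/2}\}.
\]
Iteration with $v(-\infty)=(1,0)$ yields $u$, its limits, and its dependence on the parameters.

The set $|\lambda|\le R$ is an interval of length $O(1/F)$, and is empty for large $\im E$. Crossing it costs a factor $e^{C/F}$ by Gronwall's lemma. Beyond it the Volterra estimate applies again. The solution $f$ is obtained in the same way, starting from $+\infty$ with the roles of $b_\pm$ exchanged. \hfill$\Box$

\subsection{Smooth potentials}

Let $V$ be real and smooth, and fix $F$. For real $E$, Lemma \ref{jost} gives $f'\bar f-f\bar f'=2i$. Therefore
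\begin{equation}\label{uJ}
u=2\im(\bar Jf).
\end{equation}
In particular $J\ne0$ on the real axis. A zero with $\im E>0$ would be a nonreal eigenvalue of $H$. So $J$, as a function of $e^{iE/F}$, has no zeros in the closed unit disc and equals $1$ at the origin. We can thus write
\[
\log J=-\sum_{j>0}c_je^{ijE/F},
\]
and define $c(\zeta)=-2\log|J(F\zeta)|$. It has mean zero on the real axis. Put $\tilde f=f/2J$. By \eqref{uJ}, $\im\tilde f=uw/4$ for real $E$, and Stone's formula gives \eqref{spec}.

To prove equality in \eqref{rule} we study
\[
A(x,E):=u\,\partial_E\tilde f-\tilde f\,\partial_Eu .
\]
Let $\chi\in C_0^\infty$ satisfy $\sum_j\chi(x+2\pi j)=1$.

\begin{lemma}\label{A}
The functions $J$ and $f$ are $C^1$ in $E$ up to the real axis. If $Z$ is real, smooth and periodic with mean zero, then uniformly in $\im E\ge0$, as $|E|\to\infty$,
\begin{equation}\label{rho}
\rho(E):=\int\chi ZA\,dx=-\frac1{2FE}\int_0^{2\pi}VZ\,dx+O(|E|^{-3/2}).
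\end{equation}
\end{lemma}

\begin{proof}
Let $\partial$ denote the derivative with respect to the potential in the direction $V'$. Differentiating \eqref{cov} in $s$ gives
\[
F\partial_Eu=u'-\partial u,\qquad F\partial_Ef=f'-\partial f,\qquad F\partial_EJ=-\partial J .
\]
This proves the first claim. Since $u'\tilde f-u\tilde f'=1$, it also gives
\[
FA=-1-u\,\partial\tilde f+\tilde f\,\partial u .
\]
Cauchy's estimate in the potential and Lemma \ref{jost} show that $\partial u=O(u_0)$, $\partial f=O(f_0)$ and $\partial J=O(1)$. Also $1/J$ is bounded, and $u_0f_0=1/\lambda$. So $\tilde A:=A+1/F$ is $O(|E|^{-1/2})$ for bounded $x$.

Let $q=V-Fx-E$. Both $y=u$ and $y=\tilde f$ satisfy $y''=qy$ and $(\partial_Ey)''=q\,\partial_Ey-y$. With $G=u'\partial_E\tilde f'-\tilde f'\partial_Eu'$ we find $A''=2qA+2G$ and $G'=qA'-1$. Hence $A'''=4qA'+2q'A-2$, that is,
\[
4E\tilde A'=-\frac2FV'-\tilde A'''+4(V-Fx)\tilde A'+2(V'-F)\tilde A .
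\]
Since $\int\chi Z=0$, there is $\phi\in C_0^\infty$ with $\phi'=\chi Z$. Integrate the last equation against $\phi$ and move all derivatives off $\tilde A$. The result is
\[
-4E\int\tilde A\phi'=\frac2F\int V\phi'+O(|E|^{-1/2}).
\]
As $\int\tilde A\phi'=\int A\phi'$, this is \eqref{rho}.
\end{proof}

Now consider the potentials $tV$, $0\le t\le1$, and denote $\partial_t$ by a dot. By Lemmas \ref{jost} and \ref{A}, $t\mapsto c$ is smooth with values in $C^1$. Let $\xi=\im\log J$.

For real $E$ we have $(\dot u'u-\dot uu')'=Vu^2$. Cauchy's estimate in $t$ shows that this Wronskian vanishes at $-\infty$, and that $\dot f=o(f_0)$ and $\dot f'=o(\lambda f_0)$ at $+\infty$. By \eqref{uJ} the Wronskian therefore tends to $4\im(\bar J\dot J)$ at $+\infty$. Thus
\begin{equation}\label{xi}
\dot\xi(E)=\frac w4\lim_{X\to\infty}\int_{-\infty}^XVu^2\,dx,
\end{equation}
locally uniformly in $E$. Here and below $w$ and $c$ are evaluated at $E/F$.

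Since $\xi=\frac i2\sum_j\operatorname{sign}(j)c_je^{ijE/F}$, Parseval's identity gives
\[
\pi\frac d{dt}Q(c)=\int_0^{2\pi F}(\partial_Ec)\,\dot\xi\,dE .
\]
On the real axis $\im A=\frac14u^2\partial_Ew$. Take $Z=V$ in Lemma \ref{A}, and let $L=2\pi FM$ with $M\in\mathbb N$. By \eqref{cov},
\[
\int_{-L}^L\im\rho\,dE=\frac14\int_0^{2\pi F}\partial_Ew\int_\R\ \sum_{j=-M}^{M-1}\chi(x-2\pi j)\,Vu^2\,dx\,dE .
\]
By \eqref{xi} and an integration by parts in $x$, the right side tends to $\pi\frac d{dt}Q(c)$ as $M\to\infty$.

On the other hand, $\rho$ is holomorphic in the upper half plane and continuous on its closure. Replacing $[-L,L]$ by a semicircle and using \eqref{rho} for the potential $tV$, we see that the left side tends to $\pi t\|V\|^2/2F$. Hence
\[
\frac d{dt}Q(c)=\frac{t\|V\|^2}{2F}.
\]
At $t=0$ the function $J$ is constant by \eqref{cov}, so $c=0$. Integration over $t$ gives $Q(c)=\|V\|^2/4F$.

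\subsection{Square integrable potentials}

Choose real smooth $V^{(n)}\to V$ in $L^2$, with mean zero. By the smooth case, $Q(c^{(n)})=\|V^{(n)}\|^2/4F$. A subsequence of the $c^{(n)}$ therefore converges weakly in $H^{1/2}$, and almost everywhere, to a function $c$ satisfying \eqref{rule}. By \eqref{LM} the functions $e^{c^{(n)}}$ are bounded in $L^2(0,2\pi)$, so they converge to $e^c$ in $L^1(0,2\pi)$.

The corresponding operators converge to $H$ on the core $C_0^\infty$, hence in the strong resolvent sense. By Lemma \ref{left}, the transforms $\widehat\phi$ and $\widehat\psi$ converge locally uniformly. So \eqref{spec} passes to the limit for continuous $g$ of compact support. This identifies the spectral measures, and \eqref{spec} follows for all bounded Borel $g$. Theorem \ref{sum} is proved. \hfill$\Box$

\end{document}
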